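\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Paucity for the moment curve in an asymptotically sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Vinogradov system of degree $k$ in $2s$ variables has $s!N^s+O(N^{s-\delta})$ solutions in $\{1,\dots,N\}$ for all $s\le(1-o(1))k(k+1)/2$, a range that is optimal up to the $o(1)$. The proof repeatedly doubles a minimal family of non-diagonal solutions, under the control of entropy inequalities, until half of the variables lie in one residue class.
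\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma_k(t)=(t,t^2,\dots,t^k)$ be the moment curve, and let $J_{s,k}(N)$ count the solutions of
\begin{equation}\label{system}
\gamma_k(x_1)+\dots+\gamma_k(x_s)=\gamma_k(y_1)+\dots+\gamma_k(y_s)
\end{equation}
in integers $1\le x_i,y_i\le N$. A solution is \emph{diagonal} if the $y_i$ are a rearrangement of the $x_i$. There are $s!N^s+O(N^{s-1})$ of these. Set $K=k(k+1)/2$. The left side of \eqref{system} takes $O(N^K)$ values, so $J_{s,k}(N)\gtrsim N^{2s-K}$, and the diagonal solutions are negligible once $s>K$. The \emph{paucity problem} asks whether almost all solutions are diagonal when $s<K$. For $s\le k$, Newton's identities leave no other solutions. Vaughan and Wooley \cite{VW} settled the case $s=k+1$, $k\ge3$. We know of no published case with $s\ge k+2$. See \cite{Wpau} for related systems, and \cite{SW} for systems whose degrees are very large compared with $s$.

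The same threshold appears in Fourier analysis. The counting proofs of square function estimates \cite{Fe,Co,GGPRY} rest on the absence of non-diagonal solutions, so they stop at $L^{2k}$. Guth and Maldague \cite{GM} went past this point by high-low methods and reached the sharp exponent $K+1$. Decoupling \cite{BDG} and efficient congruencing \cite{Wcub,Wnest} give $J_{s,k}(N)\lesssim_\eta N^{s+\eta}$ for all $s\le K$, and for $k=2$ the loss $N^\eta$ was recently removed below the critical exponent \cite{DFGGL}. Such inequalities show that the count has diagonal size, but they do not distinguish the diagonal solutions from the others. We prove that the explanation by counting remains true far beyond $L^{2k}$, up to an error with a power saving.

\begin{theorem}\label{main}
For every $\e>0$ there is $k_0(\e)$ such that, if $k\ge k_0(\e)$ and $1\le s\le(1-\e)k(k+1)/2$, then
\[ J_{s,k}(N)=s!N^s+O(N^{s-\delta})\qquad\text{for some }\delta=\delta(k)>0. \]
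\end{theorem}

It follows, with $e(t)=e^{2\pi it}$, that for all coefficients $|a_x|\le1$,
\[ \int_{[0,1]^k}\Big|\sum_{x\le N}a_xe(\theta\cdot\gamma_k(x))\Big|^{2s}d\theta=s!\Big(\sum_{x\le N}|a_x|^2\Big)^s+O(N^{s-\delta}). \]
For these sums the square function inequality thus becomes an asymptotic identity with the Gaussian constant. For large $k$ this covers every even exponent in \cite{GM}, in a range asymptotically twice as long.

The proof does not use the symmetries of the moment curve. Let $\phi=(\phi_1,\dots,\phi_k)$ be integer polynomials such that $1,\phi_1,\dots,\phi_k$ are linearly independent. For $h\in\Z^k$, let $J_s(N;h)$ count the solutions of $\sum_{i\le s}(\phi(x_i)-\phi(y_i))=h$ in integers $1\le x_i,y_i\le N$. Theorem \ref{main} is a special case of the following.

\begin{theorem}\label{general}
For every $\e>0$ there is $k_0(\e)$ such that, if $k\ge k_0(\e)$ and $1\le s\le(1-\e)K$, then for some $\delta=\delta(\phi)>0$,
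\[ J_s(N;0)=s!N^s+O(N^{s-\delta})\qquad\text{and}\qquad \max_{h\ne0}J_s(N;h)=O(N^{s-\delta}). \]
\end{theorem}

For the moment curve, the bound $J_s(N;h)=o(N^s)$ was known for all $s<K$ when $h$ is fixed and $(h_1,\dots,h_{k-1})\neq0$ \cite{BH,Wsub}. Our bound is uniform in $h$ and includes $h=(0,\dots,0,h_k)$. We do not settle the last $o(k^2)$ values of $s$ below $K$. The threshold $k_0(\e)$ is computable but very large, and we do not compute $\delta$.

We now define the objects used in the proof. Fix $\phi$ and $0<\e\le1/10$. Constants in $\lesssim$ and $O(\cdot)$ may depend on everything except $N$ and quantities that vary with $N$. Let $I$ be the set of integers in $(x_0,N]$, where $x_0=x_0(\phi)\ge0$ is fixed in Lemma \ref{few}. For the moment curve, $x_0=0$.

A \emph{signed set} is a finite set $E$ with signs $\sigma_i=\pm1$. It is \emph{balanced} if the signs sum to zero. For $x\in I^E$, $\X\subset I^E$ and $A\subset E$, write
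\[ x_A=(x_i)_{i\in A},\qquad \X_A=\{x_A:x\in\X\},\qquad Z_A(x)=\sum_{i\in A}\sigma_i\phi(x_i). \]
Call $x$ a \emph{solution} if $Z_E(x)=0$, and \emph{reduced} if $x_i\ne x_j$ whenever $\sigma_i\ne\sigma_j$. Let $R_t(N)$ be the number of reduced solutions on a balanced set of size $2t$. We want a power saving over $R_t(N)\approx N^t$, and we argue by contradiction from the following hypothesis.
\begin{itemize}
\item[(H)] There is a positive integer $s\le(1-\e)K$ with $\limsup_{N\to\infty}\log R_s(N)/\log N\ge s$, and $s$ is the least such integer.
\end{itemize}

Under (H), put $r=s-1$ and restrict $N$ to a sequence along which $R_s(N)\ge N^{s-o(1)}$. In \S\ref{prime} we choose primes $q=q(N)=N^{o(1)}$ that dominate all other small losses. Write $X\lessapprox Y$ for $X\le q^{o(1)}Y$, and $X\approx Y$ if both $X\lessapprox Y$ and $Y\lessapprox X$. Let $\kappa$ be the least positive integer with $\kappa(\kappa+1)/2\ge(1+\e)s$. Since $(1+\e)s\le K$, we have $\kappa\le k$. Set
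\[ \psi=(\phi_1,\dots,\phi_\kappa),\qquad \Delta(t_1,\dots,t_\kappa)=\det\big(\psi_j'(t_i)\big)_{i,j\le\kappa}. \]
The polynomial $\Delta$ is nonzero because the $\psi_j'$ are linearly independent.

\begin{definition}
A \emph{family} on $E$ is a nonempty set $\X=\X(N)\subset I^E$ of reduced solutions, given for each $N$ in a subsequence. It is a \emph{clustered family of type} $(D,a,g,n)$, where $D\ge1$, if the following hold.
\begin{enumerate}
\item $E$ is balanced, $|E|=2(r+D)$, and $|\X|\gtrapprox N^{r+D}q^{-g}$.
\item There are a set $C\subset E$ of size $a$ and an integer $\tau=\tau(N)$ such that $x_i\equiv\tau\pmod q$ for all $x\in\X$ and $i\in C$.
\item There is a set $G\subset E\setminus C$ of size $n$ such that $q\nmid\Delta(x_B)$ for all $x\in\X$ and all $B\subset G$ of size $\kappa$.
\end{enumerate}
We call $D$ the \emph{excess}, $g$ the \emph{cost}, $C$ the \emph{cluster} and $G$ the set of \emph{guards}. The sets $E,C,G$ and the type do not depend on $N$.
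\end{definition}

The next two propositions contradict each other. Since (H) forces $s>k/2$, they rule out (H) for large $k$.

\begin{proposition}\label{lower}
Assume \emph{(H)}. Every clustered family with $r+2D\le a\le K$ and $n\ge\kappa$ satisfies $2g-a\ge(1+\e)s$.
\end{proposition}

\begin{proposition}\label{upper}
Assume \emph{(H)}, and suppose that $s$ is sufficiently large in terms of $\e$ alone. Then there is a clustered family with $r+2D\le a\le K$, $n\ge\kappa$ and $2g-a<(1+\e)s$.
\end{proposition}

After the preliminaries in \S\ref{prelim}, we prove Proposition \ref{lower} in \S\ref{lowersec} by counting congruences. Proposition \ref{upper} occupies \S\ref{entropy} and \S\ref{uppersec}, and Theorem \ref{general} is deduced in \S\ref{final}. The only deep input is the mean value theorem, Theorem \ref{vmvt}. The next two subsections are informal and are not used in the proofs.

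\subsection{A basic doubling scheme}

Suppose that there are about $N^s$ reduced solutions in $2s$ variables. Restricting one variable to a class modulo $q$ costs a factor $q^{-1}$. Choose a set $S$ that contains the cluster and slightly more than half of all the variables. Cauchy--Schwarz produces many pairs $(x_S,x_S')$ with equal sums. These are solutions in $2|S|$ variables, with twice the cluster and twice the cost. Because $S$ is the larger side, each sum has many representations, so most pairs are non-diagonal.

After about $\log_2s$ steps, $a\sim s$ variables lie in one class. The cost is $q^{-a}$, as if they were independent, and there are only $2s+O(\log s)$ variables in all. On the other hand, the sum of the clustered variables lies in a coset of a subgroup of index about $q^K$. Fewer than $s$ variables remain, so their sums are essentially distinct by the minimality of $s$. They reach that coset with probability $q^{-K}$. A last application of Cauchy--Schwarz bounds the normalized count by $q^{-(a+K)/2}$. This is smaller than $q^{-a}$ exactly when $a<K$.

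\subsection{Cancellation and the role of entropy}

Doubling fails at an index $i\in S$ if $x_i$ is determined by the variables outside $S$. Then $x_i=x_i'$ and the two copies cancel, although the cost still doubles. Losing a fixed proportion of the cluster in this way would lose a constant factor in the range of $s$. We cannot discard the offending solutions in advance, because clustered solutions are rare and might all be of this kind.

We use entropy to record which variables determine which. By minimality, any $r$ variables are independent and any $r+2D$ variables determine the rest. Hence at most $D$ variables cancel in one step, which is harmless when $a$ is much larger than $D$. At the start, however, $a$ and $D$ are comparable. There we add indices to the complement of $S$ one at a time and watch the entropy gained with each. If many clustered variables become determined during a stretch, the gain per index must drop. The gain is decreasing and lies in $[0,1]$, so at some dyadic scale the drop is small. Doubling at that scale improves $D/a$ much more than it damages the cluster.

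\vspace{1mm}
\noindent\textbf{Sources of the ideas.} Repeated doubling by Cauchy--Schwarz is familiar from \cite{Go,CL}, and the use of an unbalanced split to dominate diagonal terms goes back to \cite{KST}. Placing variables in one residue class to impose congruences on the others is Linnik's method \cite{Li}, which also underlies efficient congruencing. Our regularization is of the kind in \cite{ANSTV}, and the limiting entropy is a form of the coarse dimension used in \cite{BB}. The two properties of entropy stated above are those of a ramp scheme \cite{BM}.

\section{Preliminaries for the proofs of Propositions \ref{lower} and \ref{upper}}\label{prelim}

\subsection{Energy and the mean value theorem}

The derivatives $\phi_1',\dots,\phi_k'$ are linearly independent, so their Wronskian is a nonzero polynomial. The following theorem therefore applies. For the moment curve it is also a consequence of \cite{BDG}.

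\begin{thm}[Wooley {\cite[Theorem 1.1]{Wnest}}]\label{vmvt}
Let $\phi_1,\dots,\phi_k$ be integer polynomials with $\det(\phi_j^{(i)})_{1\le i,j\le k}\not\equiv0$. For real $0<t\le K$, $\eta>0$, and any $\A\subset\{1,\dots,N\}$,
\[ \int_{[0,1]^k}\Big|\sum_{x\in\A}e(\theta\cdot\phi(x))\Big|^{2t}d\theta\lesssim_{\phi,t,\eta}N^\eta|\A|^t. \]
\end{thm}

For a signed set $A$ and $\Y\subset I^A$, define the \emph{energy}
\[ \En(\Y)=\#\{(x,x')\in\Y\times\Y: Z_A(x)=Z_A(x')\}. \]
By orthogonality and Theorem \ref{vmvt}, there is a function $1\le\omega(N)=N^{o(1)}$ such that
\begin{equation}\label{energy}
\En(\Y)\le\omega(N)|\A|^{|A|}\qquad\text{whenever $\Y\subset\A^A$, $\A\subset I$ and $|A|\le K$.}
\end{equation}
If $\X$ is a set of solutions on $E$ and $S\subset E$, then $Z_S=-Z_{E\setminus S}$ on $\X$. Summing over the value of $Z_S$ and applying Cauchy--Schwarz gives
\begin{equation}\label{CS}
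|\X|^2\le\En(\X_S)\,\En(\X_{E\setminus S}).
\end{equation}

\subsection{Solutions in few variables}

\begin{lemma}\label{few}
There is $x_0\ge0$ such that $R_t(N)=0$ whenever $2\le 2t\le k+1$.
\end{lemma}

\begin{proof}
Take $x_0\ge0$ beyond the real zeros of the Wronskians of $(1,\phi_1,\dots,\phi_j)$ for $1\le j\le k$. By P\'olya's generalization of Rolle's theorem \cite{Po}, a nontrivial linear combination of $1,\phi_1,\dots,\phi_k$ has at most $k$ zeros in $(x_0,\infty)$. Hence the vectors $(1,\phi(x))$ at any $k+1$ or fewer distinct points of $I$ are linearly independent. A reduced solution on a balanced set of size $2t$ gives a nontrivial relation among at most $2t$ such vectors.
\end{proof}

A \emph{collision} on a signed set $A$ is a pair of reduced tuples $x,x'\in I^A$ such that $Z_A(x)=Z_A(x')$ and $x'$ is not a rearrangement of $x$.

\begin{lemma}\label{collision}
If $R_t(N)\lesssim N^{t-\delta}$ for $1\le t\le|A|$, then there are $O(N^{|A|-\delta})$ collisions on $A$.
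\end{lemma}

\begin{proof}
A collision is a solution on two copies of $A$, with the signs reversed on the second copy. Remove pairs of equal coordinates with opposite signs until the solution is reduced. Since $x$ and $x'$ are reduced, each removed pair has one coordinate from each of them. Since $x'$ is not a rearrangement of $x$, there remain $2t$ coordinates for some $1\le t\le|A|$. Each $t$ accounts for $O(N^{|A|-t}R_t(N))$ collisions.
\end{proof}

\subsection{The choice of $q$}\label{prime}

From here to the end of \S\ref{uppersec} we assume (H). By the minimality of $s$, there is $\delta_0>0$ with $R_t(N)\lesssim N^{t-\delta_0}$ for $1\le t\le r$. Lemma \ref{collision} then gives
\begin{equation}\label{diag}
\En(\Y)\le r!\,|\Y|+O(N^{|A|-\delta_0})\qquad\text{if $|A|\le r$ and $\Y\subset I^A$ consists of reduced tuples.}
\end{equation}
Let $\lambda=\max(\log N,\omega(N),N^s/R_s(N))$, which is $N^{o(1)}$ along our sequence. Choose a prime $q\in[Q,2Q]$, where $\log Q=(\log N\cdot\log\lambda)^{1/2}$. Then $q=N^{o(1)}$ and $\lambda=q^{o(1)}$. In particular,
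\[ \log N\lessapprox1,\qquad\omega(N)\lessapprox1,\qquad R_s(N)\gtrapprox N^s, \]
and any fixed power of $q$ is eventually smaller than $N^{\delta_0}$.

\section{Proof of Proposition \ref{lower}}\label{lowersec}

Let $F=E\setminus C$ and $b=|F|=2r+2D-a$. The hypothesis $a\ge r+2D$ says that $b\le r$. We first show that
\begin{equation}\label{fillers}
|\X_F|\lesssim N^bq^{-\kappa(\kappa+1)/2}.
\end{equation}

Put $v_i=\psi^{(i)}(\tau)/i!\in\Z^\kappa$. Let $\Lambda$ be the subgroup of $(\Z/q^\kappa\Z)^\kappa$ generated by $q^iv_i$ for $1\le i\le\kappa$. The order of $q^iv_i$ divides $q^{\kappa-i}$, so $|\Lambda|\le q^{\kappa(\kappa-1)/2}$. By Taylor's formula, $\psi(t)\in\psi(\tau)+\Lambda$ modulo $q^\kappa$ whenever $t\equiv\tau\pmod q$. Therefore
\[ \sum_{i\in F}\sigma_i\psi(x_i)=-\sum_{i\in C}\sigma_i\psi(x_i) \]
lies in one fixed coset of $\Lambda$ for all $x\in\X$.

Fix $B\subset G$ of size $\kappa$, and fix $x_{F\setminus B}$ in one of at most $N^{b-\kappa}$ ways. Then $\sum_{i\in B}\sigma_i\psi(x_i)$ has at most $|\Lambda|$ possible values modulo $q^\kappa$. Each value gives $\kappa$ congruences in the $\kappa$ unknowns $x_B$, with Jacobian $\pm\Delta(x_B)\not\equiv0\pmod q$. By B\'ezout's theorem there are $O(1)$ nonsingular solutions modulo $q$. By Hensel's lemma each has one lift modulo $q^\kappa$. Since $q^\kappa\le N$,
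\[ |\X_F|\lesssim N^{b-\kappa}\,q^{\kappa(\kappa-1)/2}\,(N/q^\kappa)^\kappa, \]
which is \eqref{fillers}.

Now \eqref{diag} and \eqref{fillers} give $\En(\X_F)\lesssim N^bq^{-\kappa(\kappa+1)/2}$. Since $a\le K$, we may apply \eqref{energy} with $\A$ the class of $\tau$ in $I$, which gives $\En(\X_C)\lessapprox(N/q)^a$. By \eqref{CS},
\[ N^{a+b}q^{-2g}\lessapprox|\X|^2\lessapprox N^{a+b}q^{-a-\kappa(\kappa+1)/2}. \]
Letting $N\to\infty$ yields $2g-a\ge\kappa(\kappa+1)/2\ge(1+\e)s$. \qed

\section{Entropy set-up for Proposition \ref{upper}}\label{entropy}

\subsection{Uniform families}

The \emph{basic maps} on $I^E$ are $x\mapsto x_A$, $x\mapsto Z_A(x)$ and $x\mapsto(Z_A(x),x_i)$, for $A\subset E$ and $i\in E$.

\begin{definition}
A family $\X$ is \emph{uniform} if, for every basic map $\pi$, all nonempty fibers of $\pi$ in $\X$ have size $\approx|\X|/|\pi(\X)|$, uniformly in the fiber, and the limit
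\[ H(\pi)=\lim_{N\to\infty}\frac{\log|\pi(\X)|}{\log N} \]
exists.
\end{definition}

\begin{lemma}\label{uniform}
Every family $\X$ contains a uniform family of size $\approx|\X|$.
\end{lemma}

\begin{proof}
Let $p$ be the number of basic maps. Pigeonholing gives a subset $\X_1$ with $|\X_1|\gtrsim(\log N)^{-p}|\X|$ and numbers $d_\pi$ such that, for each $x\in\X_1$ and each $\pi$, the fiber of $\pi$ through $x$ in $\X$ has size in $[d_\pi,2d_\pi)$. In particular $|\pi(\X_1)|\le|\X|/d_\pi$. Starting from $\X_1$, repeatedly delete any nonempty fiber of any $\pi$ that has fewer than $d_\pi|\X_1|/(2p|\X|)$ remaining elements. Each fiber is deleted at most once, so at most half of $\X_1$ is removed. In what remains, every nonempty fiber of $\pi$ has size $\approx d_\pi$. Finally, pass to a subsequence along which the limits exist.
\end{proof}

Passing to this subfamily preserves the type of a clustered family. We will use two consequences of uniformity.

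First, if a basic map $\pi$ depends only on $x_S$, then
\begin{equation}\label{fibers}
\text{every nonempty fiber of $\pi$ in $\X_S$ has size }\approx|\X_S|/|\pi(\X)|.
\end{equation}
This holds because each element of $\X_S$ has $\approx|\X|/|\X_S|$ preimages in $\X$.

Second, if $x$ is uniformly distributed in $\X$, then $\pi(x)$ has Shannon entropy $(H(\pi)+o(1))\log N$. Thus $H$ obeys the usual entropy inequalities. For $A,B\subset E$, write $H(A)$ for the value of $H$ on $x\mapsto x_A$, and put $H(A|B)=H(A\cup B)-H(B)$. We identify $i$ with $\{i\}$. Then $0\le H(i|B)\le1$, and $H(A|B)$ does not increase when $B$ is enlarged.

\subsection{The entropy of a clustered family}

In this subsection $\X$ is a uniform clustered family of type $(D,a,g,n)$ with $r+2D\le K$. If $S\subset E$ and $|S|\ge r$, then $|E\setminus S|\le K$. So \eqref{energy} and \eqref{CS} give
\begin{equation}\label{bigenergy}
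\En(\X_S)\gtrapprox N^{2(r+D)-|E\setminus S|}q^{-2g}=N^{|S|}q^{-2g}.
\end{equation}

\begin{lemma}\label{profile}
Let $A\subset E$.
\begin{enumerate}
\item[(a)] If $|A|\le r$, then $|\X_A|\gtrapprox N^{|A|}q^{-2g}$, and so $H(A)=|A|$. Moreover, every fiber of $Z_A$ in $\X_A$ has $\lessapprox1$ elements.
\item[(b)] If $|A|\ge r+2D$, then $H(A)=r+D$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $|A|=r$, the lower bound in (a) follows by comparing \eqref{bigenergy} with \eqref{diag}. It passes to smaller sets because deleting one coordinate divides the size of a projection by at most $N$. By Lemma \ref{collision}, only $O(N^{|A|-\delta_0})$ elements of $\X_A$ take part in a collision, so some element takes part in none. Its fiber under $Z_A$ has at most $r!$ elements. By \eqref{fibers}, all fibers have $\lessapprox1$ elements.

In (b) we have $|E\setminus A|\le r$. The tuple $x_A$ determines $Z_{E\setminus A}(x)$, which by (a) leaves $\lessapprox1$ choices for $x_{E\setminus A}$. Hence $H(A)=H(E)$. Since $r+D\le K$, \eqref{energy} shows that there are $\lessapprox N^{r+D}$ solutions on $E$ in total. Therefore $H(E)=r+D$.
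\end{proof}

The \emph{closure} of $U\subset E$ is
\[ \overline U=\{i\in E:H(i|U)=0\}. \]
It contains $U$. Adding elements of $\overline U$ to any set that contains $U$ does not change its entropy. In particular,
\begin{equation}\label{closed}
H(\overline U)=H(U),\qquad H(i|\overline U)=H(i|U)>0\quad\text{for }i\notin\overline U.
\end{equation}

\begin{lemma}\label{closure}
If $|U|<r+D$, then $|\overline U|\le|U|+D$.
\end{lemma}

\begin{proof}
We have $H(\overline U)\le|U|<r+D$, so $|\overline U|<r+2D$ by Lemma \ref{profile}(b). Enlarge $\overline U$ to a set of size $r+2D$. Each added index contributes entropy at most $1$, so $r+D\le|U|+(r+2D-|\overline U|)$.
\end{proof}

\section{Proof of Proposition \ref{upper}}\label{uppersec}

The construction rests on three lemmas. The first provides a starting family whose cost equals the size of its cluster. The freedom in $m$ will let us end with a cost close to $s$, rather than the next power of two.

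\begin{lemma}[Initial family]\label{start}
Let $m\ge2$ be even, and suppose that $\kappa\le n\le r-1$ and $r+2\le K$. Then there is a uniform clustered family of type $(2m-1,m,m,n)$.
\end{lemma}

In the other two lemmas, $\X$ is a uniform clustered family of type $(D,a,g,n)$ with $r+2D\le K$.

\begin{lemma}[Doubling]\label{double}
Let $U\subset E\setminus(C\cup G)$ have size $r+j$, where $0\le j<D$, and put $c=|\overline U\cap C|$. Then $c\le D$, and there is a uniform clustered family of type $(D',2(a-c),2g,n')$ with
\[ 1\le D'\le2D-j,\qquad n-D\le n'\le n. \]
\end{lemma}

\begin{lemma}[Choice of scale]\label{choice}
Let $L\ge12$ and $M$ be integers. Suppose that $a\le M$, $2^{L+1}\le D\le M$ and $n\le r/2$, and that $r$ is sufficiently large in terms of $L$ and $M$. Then there is $U\subset E\setminus(C\cup G)$ of size $r+j$ with
\[ 2^{-L-1}D\le j\le D/2\qquad\text{and}\qquad|\overline U\cap C|\le\frac{12}{L}\,j. \]
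\end{lemma}

We deduce the proposition first and prove the lemmas afterwards.

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{upper}]
Put $L=\lceil300/\e\rceil$ and $m_0=L2^{L+1}$. Throughout, $s$ is large in terms of $\e$. Choose the integer $\ell$ with $m_0\le2^{-\ell}(1+\e/2)s<2m_0$. Let $m$ be the least even integer that is at least $2^{-\ell}(1+\e/2)s$. Then $m_0\le m\le2m_0$ and $\ell\le\log_2s$, and $g_*=2^\ell m$ satisfies
\begin{equation}\label{gstar}
(1+\e/2)s\le g_*\le(1+\e/2)(1+1/L)s.
\end{equation}

Start with the family of Lemma \ref{start} for this $m$ and for $n=\lfloor s/10\rfloor$. This is allowed because $\kappa\le2\sqrt s+1$. We will apply Lemma \ref{double} exactly $\ell$ times, so that the final cost is $g_*$. Track the ratios
\[ \alpha=a/g,\qquad\beta=D/g. \]
Initially $\alpha=1$ and $\beta<2$. A step with parameters $j$ and $c$ changes them to
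\begin{equation}\label{step}
\alpha'=\alpha-\frac cg,\qquad\beta'\le\beta-\frac{j}{2g}.
\end{equation}

\vspace{1mm}
\noindent\fbox{First stage} Choose $\ell_1=\ell_1(L)$ with $2(1-2^{-L-2})^{\ell_1}\le1/L$, and put $M=2^{\ell_1+2}m_0$. Both depend only on $\e$, so we may assume that $\ell>\ell_1$. During the first $\ell_1$ steps we have $a\le g\le M$ and $D\le2g\le M$.

As long as $\beta>1/L$, we have $D>m_0/L=2^{L+1}$, and we take $U$ from Lemma \ref{choice}. By \eqref{step},
\[ \beta'\le(1-2^{-L-2})\beta,\qquad\alpha-\alpha'\le\frac{12}{L}\cdot\frac jg\le\frac{24}{L}(\beta-\beta'). \]
The first inequality shows that $\beta\le1/L$ after at most $\ell_1$ steps. The second telescopes, so $\alpha$ decreases by at most $48/L$ in this stage. Let $D_1$ and $g_1$ be the excess and the cost at its end. Then $D_1\le M$, $D_1\le g_1/L$ and $g_1\ge L$.

\vspace{1mm}
\noindent\fbox{Second stage} In each remaining step, take any $U\subset E\setminus(C\cup G)$ of size $r+D-1$. Such a set exists, because before the last step $a\le g_*/2\le0.55s$ and $n\le0.1s$. Now $j=D-1$, so $D'\le D+1$. Since $c\le D$, the total decrease of $\alpha$ in this stage is at most
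\[ \sum_{i\ge0}\frac{D_1+i}{2^ig_1}=\frac{2D_1+2}{g_1}\le\frac4L. \]

\vspace{1mm}
\noindent\fbox{Conclusion} In both stages $D\le M+\ell$. Hence
\[ r+2D\le(1+\e/4)s\le K \]
throughout, as the lemmas require. At most $\ell(M+\ell)$ guards are lost, so at the end $n\ge s/20\ge\kappa$. The final family has $g=g_*$ and $(1-52/L)g_*\le a\le g_*$. Using \eqref{gstar}, $L\ge300/\e$ and $\e\le1/10$, we get
\[ a\ge(1-52/L)(1+\e/2)s\ge(1+\e/4)s\ge r+2D \]
and
\[ a\le2g-a\le(1+52/L)(1+\e/2)(1+1/L)s<(1+\e)s\le K. \qedhere \]
\end{proof}

\subsection{The initial family}

\begin{proof}[Proof of Lemma \ref{start}]
Let $E$ be balanced of size $2s=2r+2$. Apply Lemma \ref{uniform} to the set of all reduced solutions on $E$. The result is a uniform clustered family $\X^0$ of type $(1,0,0,0)$. Partition $E=U\sqcup V\sqcup P$ with $|U|=|V|=r-1$ and $|P|=4$. Fix $i_0\in P$ and a set $G\subset V$ of size $n$.

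Let $B\subset G$ have size $\kappa$. Since $\Delta$ is a nonzero polynomial, $O(N^\kappa/q)$ tuples in $I^B$ satisfy $q\mid\Delta(x_B)$. By Lemma \ref{profile}(a), $|\X^0_B|\gtrapprox N^\kappa$. By uniformity, these tuples account for a proportion $\lessapprox q^{-1}$ of $\X^0$. Delete them for every $B$, restrict $x_{i_0}$ to its most popular class $\tau$ modulo $q$, and apply Lemma \ref{uniform} again. This gives a uniform clustered family $\X$ of type $(1,1,1,n)$, with $C=\{i_0\}$.

Given $x\in\X$, the number of $x'\in\X$ with $x'_U=x_U$ is $\approx|\X|/|\X_U|\gtrapprox N^2/q$. Let $i\notin U$. Among these $x'$, the proportion for which $x'_i$ takes a prescribed value is
\[ \lessapprox|\X_U|/|\X_{U\cup\{i\}}|=N^{-1+o(1)}, \]
by Lemma \ref{profile}(a). The same statements hold with $V$ in place of $U$.

Consider the sequences $x^1,\dots,x^m$ in $\X$ such that $x^{u+1}$ agrees with $x^u$ on $U$ when $u$ is odd and on $V$ when $u$ is even. Require also that each of the other coordinates of $x^{u+1}$ differs from all coordinates of $x^1,\dots,x^u$. By the preceding paragraph, the number of these sequences is
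\[ \gtrapprox N^sq^{-1}(N^2/q)^{m-1}=N^{r+2m-1}q^{-m}. \]
To each sequence attach the tuple
\begin{equation}\label{chain}
(x^1_V,\ x^1_P,\ x^2_P,\ \dots,\ x^m_P,\ x^m_V),
\end{equation}
giving the coordinate $x^u_i$ the sign $(-1)^{u-1}\sigma_i$. Its index set has size $2(r+2m-1)$, and it is balanced because $m$ is even. The shared coordinates cancel in the identity $\sum_u(-1)^{u-1}Z_E(x^u)=0$, so \eqref{chain} is a solution. It is reduced, because each $x^u$ is reduced and the listed coordinates from different $x^u$ are distinct.

The tuple \eqref{chain} determines the sequence up to $\lessapprox1$ choices. Indeed, $x^1_V$ and $x^1_P$ determine $Z_U(x^1)$, which leaves $\lessapprox1$ choices for $x^1_U=x^2_U$ by Lemma \ref{profile}(a). Then $x^2_U$ and $x^2_P$ determine $Z_V(x^2)$, and so on. There are therefore $\gtrapprox N^{r+2m-1}q^{-m}$ distinct tuples \eqref{chain}. Take the $m$ copies of $i_0$ as the cluster and the copy of $G$ in $x^1_V$ as the guards, and apply Lemma \ref{uniform}.
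\end{proof}

\subsection{Doubling}

\begin{proof}[Proof of Lemma \ref{double}]
By Lemma \ref{closure}, $|\overline U\setminus U|\le D$. Since $U$ is disjoint from $C\cup G$, both $c$ and $|\overline U\cap G|$ are at most $D$. Put $S=E\setminus\overline U$ and write $|S|=r+D'$. Then $D'=r+2D-|\overline U|$, so
\[ 1\le D-j\le D'\le2D-j. \]

Consider the pairs $(x,x')\in\X_S\times\X_S$ with $Z_S(x)=Z_S(x')$. They are solutions on the balanced set formed by two copies of $S$, with the signs reversed on the second copy. By \eqref{bigenergy} there are $\gtrapprox N^{r+D'}q^{-2g}$ of them.

We claim that almost all of them are reduced. Fix $i\in S$. By \eqref{fibers}, in any fiber of $Z_S$ in $\X_S$, the proportion of $x'$ for which $x_i'$ takes a prescribed value is at most $N^{-\eta_i+o(1)}$, where
\[ \eta_i=H(Z_S,x_i)-H(Z_S). \]
On $\X$, the sum $Z_S=-Z_{\overline U}$ is a function of $x_{\overline U}$. Conditioning on less information does not decrease entropy, so $\eta_i\ge H(i|\overline U)$, which is positive by \eqref{closed}. Hence for each $x$, all but a proportion $o(1)$ of the $x'$ in its fiber have no coordinate equal to a coordinate of $x$. For these $x'$ the pair is reduced, since $x$ and $x'$ are reduced separately.

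Take both copies of $C\cap S$ as the new cluster and the first copy of $G\cap S$ as the new guards. Lemma \ref{uniform} completes the proof.
\end{proof}

\subsection{The choice of scale}

\begin{proof}[Proof of Lemma \ref{choice}]
We construct a chain of sets $U_u\subset E\setminus(C\cup G)$ with $|U_u|=r+u$, for $-a\le u\le2D$. Choose $U_{-a}$ arbitrarily. At least $r/2$ indices lie outside $C\cup G\cup U_{-a}$, and we call them \emph{available}.

Given $U_u$, color each available index $y$ by the vector
\[ \big(\lfloor L\,H(y|U_u\cup Y)\rfloor\big)_{Y\subset C}. \]
Keep only the largest color class available. Remove one index $y_u$ from it, and set $U_{u+1}=U_u\cup\{y_u\}$. There are at most $(L+1)^{2^M}$ colors and at most $3M$ steps, so the construction can be completed when $r$ is large in terms of $L$ and $M$.

For $Y\subset C$ put
\[ \rho_Y(u)=L^{-1}\lfloor L\,H(y_u|U_u\cup Y)\rfloor,\qquad\rho=\rho_\emptyset. \]
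Each $\rho_Y$ takes values in $[0,1]$ and is nonincreasing. Indeed, if $u<u'$, then $y_{u'}$ had the same color as $y_u$ at step $u$, and $U_u\subset U_{u'}$.

Fix $1\le j\le D/2$. By both parts of Lemma \ref{profile},
\[ D=H(U_{2D})-H(U_0)=\sum_{u=0}^{2D-1}H(y_u|U_u)\le j+(2D-j)\big(\rho(j)+1/L\big). \]
It follows that
\begin{equation}\label{slope}
\rho(j)\ge\frac{D-j}{2D-j}-\frac1L\ge\frac13-\frac1{12}=\frac14.
\end{equation}

Let $Y=\overline{U_j}\cap C$ and $c_j=|Y|$. The set $U_{-c_j}\cup Y$ has exactly $r$ elements, so $H(Y|U_{-c_j})=c_j$ by Lemma \ref{profile}(a). On the other hand, $H(Y|U_j)=0$. The chain rule gives
\begin{equation}\label{chainrule}
c_j=\sum_{u=-c_j}^{j-1}\big(H(Y|U_u)-H(Y|U_{u+1})\big)=\sum_{u=-c_j}^{j-1}\big(H(y_u|U_u)-H(y_u|U_u\cup Y)\big).
\end{equation}
Since $Y\subset\overline{U_j}$, we have $\rho_Y(j)=\rho(j)$. So for every $u<j$,
\[ H(y_u|U_u\cup Y)\ge\rho_Y(u)\ge\rho_Y(j)=\rho(j). \]
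In \eqref{chainrule}, bound $H(y_u|U_u)$ by $1$ when $u<0$ and by $\rho(u)+1/L$ when $u\ge0$. After rearranging, we obtain
\[ c_j\,\rho(j)\le\frac jL+\sum_{u=0}^{j-1}\big(\rho(u)-\rho(j)\big)=\frac jL+\sum_{u=1}^{j}u\,\big(\rho(u-1)-\rho(u)\big). \]
Together with \eqref{slope}, this yields
\[ \frac{c_j}{j}\le\frac4L+4\sum_{u=1}^j\frac uj\,\big(\rho(u-1)-\rho(u)\big). \]

Sum this inequality over the $L$ largest powers of two $j\le D/2$. They exist because $D\ge2^{L+1}$, and all are at least $2^{-L-1}D$. For fixed $u$, the sum of $u/j$ over powers of two $j\ge u$ is at most $2$. The differences $\rho(u-1)-\rho(u)$ are nonnegative and sum to at most $1$. Therefore $\sum_jc_j/j\le4+8=12$. Some $j$ has $c_j\le12j/L$, and we take $U=U_j$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{final}

We may assume that $\e\le1/10$. Under (H), Lemma \ref{few} gives $s>k/2$. For $k$ large in terms of $\e$, Propositions \ref{lower} and \ref{upper} would then both apply, which is impossible. So (H) is false for such $k$.

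Now let $s\le(1-\e)K$ be as in the theorem, and use this conclusion with $\e/2$ in place of $\e$. For large $k$ we have $s+1\le(1-\e/2)K$. Hence there is $0<\delta_1<1/2$ with
\begin{equation}\label{saving}
R_t(N)\lesssim N^{t-\delta_1}\qquad\text{for }1\le t\le s+1.
\end{equation}

Let $f(\theta)=\sum_{x\le N}e(\theta\cdot\phi(x))$. The solutions counted by $J_s(N;h)$ in which some variable is at most $x_0$ number $O(\int|f|^{2s-1})$. By Theorem \ref{vmvt} this is at most $N^{s-1/2+o(1)}$, uniformly in $h$. We may therefore restrict all variables to $I$.

\vspace{1mm}
\noindent\underline{The case $h=0$.} Removing pairs $x_i=y_j$ from a non-diagonal solution leaves a reduced solution in $2t$ variables, with $1\le t\le s$. By \eqref{saving}, the number of non-diagonal solutions is
\[ \lesssim\sum_{t=1}^sN^{s-t}R_t(N)\lesssim N^{s-\delta_1}. \]
There are $s!N^s+O(N^{s-1})$ diagonal solutions, which proves the first assertion.

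\vspace{1mm}
\noindent\underline{The case $h\ne0$.} Remove pairs in the same way. Since $h\neq0$, some variables remain. It suffices to show that, for $1\le t\le s$ and $E$ balanced of size $2t$, there are $O(N^{t-\delta_1/3})$ reduced $x\in I^E$ with $Z_E(x)=h$, uniformly in $h$.

Choose $S\subset E$ of size $t+1$, and let $\Y$ be the set of tuples in $I^S$ that take part in a collision. By Lemma \ref{collision} and \eqref{saving}, both $|\Y|$ and $\En(\Y)$ are $O(N^{t+1-\delta_1})$. If $x_S\notin\Y$, then $x_{E\setminus S}$ determines $x_S$ up to rearrangement, so there are $O(N^{t-1})$ such $x$. By Cauchy--Schwarz and \eqref{energy}, the number of $x$ with $x_S\in\Y$ is at most
\[ \En(\Y)^{1/2}\,\En(I^{E\setminus S})^{1/2}\le N^{t-\delta_1/2+o(1)}. \]
This proves Theorem \ref{general} with $\delta=\delta_1/3$, and hence Theorem \ref{main}. \qed

\end{document}
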